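\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\DeclareMathOperator{\mad}{mad}
\DeclareMathOperator{\AT}{AT}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\dev}{dev}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\title{Exact density of Alon--Tarsi-critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that for all sufficiently large $d$, every $d$-colorable graph of maximum average degree at most $d+1-\frac2d$ has Alon--Tarsi number at most $d$. In particular, such a graph is $d$-list-colorable, even online. The threshold $d+1-\frac2d$ is best possible.

We deduce that for large $k$, the ordinary, list, online and Alon--Tarsi notions of a $k$-critical graph coincide for $n$-vertex graphs with fewer than $(k-\frac2{k-1})\frac n2+1$ edges. Hence the Kostochka--Yancey bound holds exactly in all four settings, with the same extremal graphs.
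\end{abstract}
\maketitle

\section{Introduction}
\emph{Graphs} are simple, while \emph{multigraphs} may have parallel edges. Loops are never allowed.

\subsection{Background: Proper coloring}
A graph $G$ is \emph{$k$-critical} if $\chi(G)\ge k$ and $\chi(F)<k$ for every proper subgraph $F$. Let $f(n,k)$ be the least number of edges in such a graph on $n$ vertices. Lower bounds on $f(n,k)$ go back to Dirac \cite{Dirac} and Gallai \cite{Gallai}, and the correct growth rate was found by Kostochka and Yancey.

\begin{theorem}[\cite{KY,KY2}]\label{thm:KY}
If $k\ge4$ and $G$ is a $k$-critical graph on $n$ vertices, then
\begin{equation}\label{eq:KY}
|E(G)|\ge\Big(k-\frac2{k-1}\Big)\frac n2-\frac{k(k-3)}{2(k-1)}.
\end{equation}
Equality holds exactly for the $k$-Ore graphs, that is, the graphs built from copies of $K_k$ by Ore compositions. These exist for all $n\ge k$ with $n\equiv1\pmod{k-1}$.
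\end{theorem}

\subsection{Background: List coloring and the Alon--Tarsi number}
We write $\chi_\ell$ for the list chromatic number and $\chi_P$ for the online list chromatic number, or paint number \cite{Schauz09,Zhu}. The \emph{Alon--Tarsi number} $\AT(G)$ is the least $d$ such that $\prod_{uv\in E(G)}(x_u-x_v)$ has a monomial with nonzero coefficient and all exponents less than $d$. By theorems of Alon and Tarsi \cite{AT} and Schauz \cite{Schauz10},
\[
\chi(G)\le\chi_\ell(G)\le\chi_P(G)\le\AT(G).
\]
Replacing $\chi$ by the other three parameters defines \emph{list}, \emph{online} and \emph{Alon--Tarsi $k$-critical} graphs. Following Bradshaw \cite{B}, let $f_\ell(n,k)$ be the least number of edges in a list $k$-critical graph on $n$ vertices, and let $g_\ell(k)=\liminf_{n\to\infty}\frac2nf_\ell(n,k)-k+1$.

The proof of Theorem \ref{thm:KY} relies on permuting the colors on part of a graph, and this is impossible in the other three settings. Bounds in those settings were obtained by Kostochka and Stiebitz \cite{KS}, Kierstead and Rabern \cite{KR}, Cranston and Rabern \cite{CR}, Rabern \cite{R}, and Bradshaw, Choi, Kostochka and Xu \cite{BCKX}. Each of them guarantees average degree $k-1+\Theta(1/k)$. For list coloring, Kelly and Postle \cite{KP} obtained much more when the clique number is at most $k-\log^{10}k$. Without such a hypothesis, the first gain that does not vanish as $k$ grows is due to Bradshaw.

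\begin{theorem}[\cite{B}]
We have $g_\ell(k)\ge\frac1{28}$ for $k\ge4$, and $g_\ell(k)\ge\frac1{24}$ for $k\ge352$.
\end{theorem}

Bradshaw proved the same bounds for correspondence coloring, and he suggested that $g_\ell(k)\to1$.

\subsection{Our results}
Our main theorem says that up to the Kostochka--Yancey density, the only obstruction to any of these kinds of coloring is the absence of an ordinary coloring.

\begin{theorem}\label{thm:intro}
There is a constant $d_0$ with the following property. If $d\ge d_0$ and $G$ is a $d$-colorable multigraph with maximum average degree $\mad(G)\le d+1-\frac2d$, then $\AT(G)\le d$.
\end{theorem}

By Proposition \ref{prop:sharp}, the number $d+1-\frac2d$ cannot be increased, even if $G$ is simple and we ask only for $\chi_\ell(G)\le d$. For critical graphs we obtain the following.

\begin{theorem}\label{thm:crit}
Let $k>d_0$, and let $G$ be a graph with $n$ vertices and fewer than $(k-\frac2{k-1})\frac n2+1$ edges. If $G$ is $k$-critical in one of the ordinary, list, online and Alon--Tarsi senses, then it is $k$-critical in all four.
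\end{theorem}

Combined with Theorem \ref{thm:KY}, this gives the exact bound.

\begin{corollary}
Let $k>d_0$. Every list, online or Alon--Tarsi $k$-critical graph satisfies \eqref{eq:KY}, and in each setting the graphs attaining equality are exactly the $k$-Ore graphs. In particular, $g_\ell(k)=\frac{k-3}{k-1}$.
\end{corollary}

Our proof gives a very large $d_0$, and we do not settle small values of $k$. It also says nothing about correspondence coloring, for which \eqref{eq:KY} fails when $k=4$ (see \cite{B}).

\subsection{Our approach}
We use the potential method of \cite{KY}. As in \cite{B,BCKX}, vertices may lose colors to precolored neighbors. Our induction also carries an ordinary $d$-coloring, and every reduction preserves $d$-colorability. Thus no reduction creates a $(d+1)$-critical subgraph, and a reduction that adds few edges can be blocked only by a set of bounded potential.

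In Section \ref{sec:poly} we prove several reductions for the graph polynomial. In Section \ref{sec:pot} we find a part $Z$ of a minimum counterexample in which blocking sets are under control. In Section \ref{sec:cliques} we study the large cliques in $Z$, and in Section \ref{sec:dis} we finish by discharging. Section \ref{sec:crit} treats critical graphs and sharpness.

\subsection{Preliminaries}
Fix $d$. A \emph{rooted multigraph} is a multigraph in which each vertex $v$ also carries $r(v)\ge0$ \emph{root edges}, whose only end is $v$. Each root edge stands for a lost color. Root edges count as edges, and they count toward the degree $\deg(v)$, but they play no role in $d$-colorability.

The \emph{excess} of $v$ is $a(v)=\deg(v)-d$, and $v$ is \emph{low} if $a(v)=0$. We write $\|U,U'\|$ for the number of edges joining $U$ to $U'$, and $\overline U$ for the complement of $U$. Define
\[
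P_G=\prod_{uv}(x_u-x_v)\prod_vx_v^{r(v)}\in\mathbb Q[x_v:v\in V(G)]\big/\big(x_v^d:v\in V(G)\big),
\]
where the first product is over the non-root edges. The sign is irrelevant. We call $G$ \emph{solvable} if $P_G\ne0$. When there are no root edges, this means $\AT(G)\le d$. The empty graph is solvable.

For $S\subseteq V(G)$, we form $G/S$ by deleting $S$ and turning each edge between $S$ and $\overline S$ into a root edge. The remaining vertices keep their degrees. Adapting a definition from \cite{KR}, we call a nonempty $G$ \emph{irreducible} if $G/S$ is unsolvable for every $S\subsetneq V(G)$. In that case each such $G/S$ is irreducible too, and all excesses are nonnegative.

\section{Reductions for the graph polynomial}\label{sec:poly}
The first lemma is the polynomial form of a lemma in \cite{KR}.

\begin{lemma}\label{lem:cut}
If $G[S]$ and $G/S$ are solvable, then so is $G$. Consequently, an unsolvable $G$ has an irreducible induced subgraph, and $G$ stays unsolvable when a vertex of degree less than $d$ is deleted.
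\end{lemma}
\begin{proof}
In the expansion of $P_G$, the terms of least total degree in the variables of $S$ add up to $\pm P_{G[S]}P_{G/S}$, and these two factors use disjoint variables. This proves the first statement. It follows that a minimal unsolvable induced subgraph is irreducible. For the last statement take $S=V(G)\setminus\{v\}$.
\end{proof}

Let $p(v)=\sum_{u\in N(v)}(\|u,v\|-1)$. The next proof uses the known fact that the square of a graph polynomial has a nonzero central coefficient; see \cite{GP}.

\begin{lemma}\label{lem:parallel}
If $G$ is irreducible, then $\sum_vp(v)\le4\sum_va(v)$.
\end{lemma}
\begin{proof}
Let $Q=\prod_{\{u,v\}}(x_u-x_v)^{\lceil\|u,v\|/2\rceil}$, and let $q_v$ be its degree in $x_v$. Since $Q(x)=\pm x^qQ(x^{-1})$, the coefficient of $x^q$ in $Q^2$ is, up to sign, the sum of the squares of the coefficients of $Q$. Also, $P_G=0$ divides $Q^2\prod_vx_v^{r(v)}$. Hence some $v$ has $q_v+r(v)\ge d$, that is, $\sum_u\lfloor\|u,v\|/2\rfloor\le a(v)$.

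Pass to $G/\{v\}$ and repeat. We obtain $\sum_{\{u,v\}}\lfloor\|u,v\|/2\rfloor\le\sum_va(v)$, which implies the lemma.
\end{proof}

\begin{lemma}\label{lem:identify}
Let $G$ be unsolvable, let $T$ be a clique, and let $y,y'\notin T$.
\begin{enumerate}
\item Suppose that $y,y'$ are distinct, nonadjacent, and adjacent to all of $T$. Delete one edge from $y'$ to each vertex of $T$, and identify $y$ with $y'$. The result is unsolvable.
\item Suppose that $r(y)=0$ and $\|y,u\|\ge2$ for all $u\in T$. Delete one edge from $y$ to each vertex of $T$, obtaining $G'$. Then $G'/\{y\}$ is unsolvable.
\end{enumerate}
\end{lemma}
\begin{proof}
In (2), put $y'=y$. Let $B(z)=\prod_{u\in T}(z-x_u)$, and write $P_G=F\cdot B(x_{y'})$. The remainder of $z^d$ modulo $B(z)(z-x_y)$ vanishes at $x_u$ for every $u\in T\cup\{y\}$. By Cramer's rule, its coefficients are annihilated by the Vandermonde determinant of these variables, and hence by its multiple $F$.

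Work modulo the annihilator of $F$. Then $B(z)(z-x_y)$ divides $z^d=(z-x_y)h(z)$, where $h(z)=\sum_{i<d}z^ix_y^{d-1-i}$. So $B$ divides $h$. Since $F\cdot B(x_{y'})=0$, we conclude that $F\cdot h(x_{y'})=0$.

In (1), the coefficient of $x_{y'}^{d-1}$ in $F\cdot h(x_{y'})$ is $F|_{x_{y'}=x_y}$, which therefore vanishes. In (2), we have $h(x_y)=dx_y^{d-1}$, so $F|_{x_y=0}$ vanishes.
\end{proof}

\begin{lemma}\label{lem:swap}
Let $G$ be unsolvable, and let $v,u,u'$ be distinct vertices with $j=\|v,u\|-\|v,u'\|>0$. Suppose that $r(u)=r(u')$ and that $\|u,y\|=\|u',y\|$ for all $y\notin\{v,u,u'\}$. Then $G$ stays unsolvable when $j$ edges $vu$ are replaced by $2j$ edges $uu'$.
\end{lemma}
\begin{proof}
Write $P_G=F\cdot(x_u-x_v)^j$. Exchanging $x_u$ and $x_{u'}$ changes $F$ at most by a sign, so $F\cdot(x_{u'}-x_v)^j=0$ as well. The binomial theorem gives $F\cdot(x_u-x_{u'})^{2j}=0$.
\end{proof}

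Two vertices are \emph{twins} if they are joined by exactly one edge, have equally many root edges, and have equally many edges to each other vertex. Being equal or twins is an equivalence relation. A \emph{cluster} is a nonempty set $T$ of low vertices that are pairwise twins.

Each vertex of a cluster $T$ has $d+1-|T|$ edges that do not go to $T$. Up to the choice of the vertex these edges are the same, and we call them the \emph{slots} of $T$. A slot is either a root edge or has an \emph{end} outside $T$. If $y$ is the end of exactly one slot, then \emph{absorbing} $y$ means adding and deleting edges at $y$ so that $T\cup\{y\}$ becomes a cluster. For ordinary coloring, clusters and this operation appear in \cite{KY}.

\begin{lemma}\label{lem:cluster}
\leavevmode
\begin{enumerate}
\item Let $G$ be unsolvable. If $y$ is the end of exactly one slot of a cluster $T$ and $a(y)<|T|$, then $G$ stays unsolvable when $y$ is absorbed.
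\item Let $G$ be irreducible, and let $y\in V(G)$. For $1\le i\le j$, let $T_i$ be a cluster, and let $c_i\ne y$ be the end of exactly one of its slots. Suppose that $a(c_i)<|T_i|$, and that $y$ is the end of $m_i>\|y,c_i\|$ slots of $T_i$. If the sets $T_i\cup\{c_i\}$ are disjoint and no edge joins two of them, then
\[
a(y)\ge\sum_{i=1}^j\big(m_i|T_i|-a(c_i)-1\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T$ be a cluster of size $s$. Let $M(z)$ be the product of $z-x_w$ over its slots, where $w$ is the end of the slot, and $x_w$ is read as $0$ for a root slot. Let $g(z)$ be the remainder of $z^d$ modulo $M(z)$.

The edges meeting $T$ contribute the factor $P_T=\pm\det\big(x_u^iM(x_u)\big)_{u\in T,\,0\le i<s}$ to $P_G$. Column operations turn the last column into $x_u^d-g(x_u)=-g(x_u)$. So, as a polynomial in the variables of $T$, the factor $P_T$ has all its coefficients in the ideal generated by the coefficients of $g$. Conversely, for $i\le d-s$, a monomial with exponents $i,d-s+1,\dots,d-1$ has coefficient $\pm[z^i]g$. Thus the two sets of coefficients generate the same ideal.

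(1) Write $P_G=Q\cdot B(x_y)\cdot P_T$, where $Q=\pm P_{G-T-y}$ and $B$ is monic of degree $\deg(y)-s<d$. Then $Q\cdot B(x_y)$ annihilates $g$. Hence it annihilates the remainder $g'$ of $z^d$ modulo $M(z)/(z-x_y)$. As $g'$ does not involve $x_y$, taking the leading coefficient in $x_y$ gives $Qg'=0$. Therefore $Q\cdot P_{T\cup\{y\}}=0$ in the new graph.

(2) Let $H=G/S$, where $S$ consists of all vertices other than $y$ and those of the sets $T_i\cup\{c_i\}$. Fix $i$, drop the index, and put $m'=\|y,c\|$. One coefficient of $P_T$ in $H$ is $\pm[z^{d-s}]g$, the complete homogeneous symmetric polynomial of degree $s$ in the roots of $M$. It equals
\[
\sum_{l=0}^s\binom{l+m-1}{l}x_y^lx_c^{s-l}.
\]
Multiply this by the factor $(x_c-x_y)^{m'}x_c^{r_H(c)}$ coming from the other edges at $c$. The product has degree $d+a(c)$. Since $a(c)+1\le s$, its coefficient at $x_c^{d-1}x_y^{a(c)+1}$ is $[z^{a(c)+1}](1-z)^{m'-m}$, which is nonzero because $m'<m$.

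Multiplying these terms over all $i$, we see that the unsolvability of $H$ forces $r_H(y)+\sum_i(a(c_i)+1)\ge d$. Finally, $r_H(y)\le d+a(y)-\sum_im_i|T_i|$.
\end{proof}

\section{The potential function}\label{sec:pot}
\subsection{Setup}
Put
\[
\gamma=\frac{d+1}2-\frac1d,\qquad\text{so that}\qquad\gamma d=\binom{d+1}2-1.
\]
The \emph{potential} of a vertex set $S$ is $\rho(S)=\gamma|S|-|E(G[S])|$, where the root edges at $S$ are counted. Theorem \ref{thm:intro} is a special case of the following statement.

\begin{theorem}\label{thm:main}
Let $d\ge d_0$. If $G$ is a $d$-colorable rooted multigraph with $\rho(S)>-1$ for all $S\subseteq V(G)$, then $G$ is solvable.
\end{theorem}

We fix $\lambda=10^3$, $\eta=10^{-5}$ and $t=10^9$. We then take $J$ sufficiently large, $C$ sufficiently large in terms of $J$, and $d_0$ sufficiently large in terms of $C$. Constants implied by $O(\cdot)$ are absolute, unless a subscript shows a dependence on $J$ or $C$.

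\subsection{Properties of a minimum counterexample}
Let $G$ be a counterexample to Theorem \ref{thm:main} with the fewest vertices, then the fewest edges, and then the most pairs of twins. Write $V=V(G)$, and fix a $d$-coloring $\phi$ of $G$. By Lemma \ref{lem:cut}, $G$ is irreducible.

\begin{lemma}\label{lem:positive}
Every nonempty $S\subsetneq V$ has $\rho(S)>0$.
\end{lemma}
\begin{proof}
The graph $G/S$ is unsolvable, $d$-colorable and smaller than $G$. So it has a set $U$ of potential at most $-1$, which means that $\rho(S\cup U)\le\rho(S)-1$. Repeating this step gives $-1<\rho(V)\le\rho(S)-1$.
\end{proof}

Let $\cost(S)=\rho(\overline S)-\rho(V)$. This is the number of edges meeting $S$, minus $\gamma|S|$. As $\cost(V)<1$, we may fix an inclusion-minimal nonempty set $X$ with $\cost(X)\le201C$.

Call a set $R\subseteq V$ \emph{tight} if $\rho(R)\le C$ and $X\not\subseteq R$. Let $Z$ be the set of vertices of $X$ that lie in no tight set. For $v\in Z$, let $e(v)$ be the number of edges at $v$ that do not go to $Z$, including root edges, and put
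\[
b(v)=a(v)+0.99\,e(v).
\]

\begin{lemma}\label{lem:Z}
The set $Z$ is nonempty, and $\sum_{v\in Z}(b(v)-1)\le402C$.
\end{lemma}
\begin{proof}
Let $\sigma$ be the potential function of $G/\overline X$. Then $\sigma(X)=-\cost(X)$. For $S\subsetneq X$, the choice of $X$ gives $\sigma(S)=\cost(X\setminus S)-\cost(X)\ge0$. For every $R\subseteq V$, Lemma \ref{lem:positive} gives
\[
\sigma(R\cap X)\le\rho(R)-\rho(R\setminus X)\le\rho(R).
\]

Let $Y=X\setminus Z$, and let $R_1,\dots,R_n$ be a minimal family of tight sets covering $Y$. Put $Q_i=R_i\cap X$. Let $Y_j$ be the set of vertices lying in at least $j$ of the sets $Q_i$, and put $X_i=Q_i\setminus Y_2$. Each $X_i$ is a nonempty proper subset of $X$. Let $g$ count the edges joining two different sets $X_i$, and let $m=\|Y,Z\|$. Counting the contribution of each vertex and each edge, we find that
\begin{align*}
nC&\ge\sum_i\sigma(Q_i)\ge g+\sum_{j\ge1}\sigma(Y_j)\ge g+\sigma(Y_2)+\sigma(Y),\\
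201nC&\le\sum_i\cost(X_i)=g+\cost(Y\setminus Y_2)\le g+\sigma(Y_2)-\sigma(Y)+m.
\end{align*}
Hence $m-2\sigma(Y)\ge200nC$.

Suppose that $Z=\emptyset$. Then $402C\ge2\cost(X)\ge200nC$, and since no $Q_i$ equals $X$, we have $n=2$. Now $\cost(X)=\cost(X_2)-\sigma(Q_1)\ge200C$, and so
\[
g+\sigma(Y_2)=\sigma(Q_1)+\sigma(Q_2)+\cost(X)\ge200C.
\]
Therefore $\rho(R_1\cup R_2)\le\rho(R_1)+\rho(R_2)-\rho(R_1\cap R_2)-g\le-198C$, a contradiction.

So $Z\ne\emptyset$, and $0\le\sigma(Y)\le nC\le m/200$. If $r'$ counts root edges in $G/\overline X$, then
\[
402C\ge2\cost(X)=\sum_{v\in X}\big(\deg(v)+r'(v)-2\gamma\big).
\]
The terms with $v\in Y$ add up to $m-2\sigma(Y)\ge0.99m$. Each term with $v\in Z$ is at least $a(v)+r'(v)-1$. Since $\sum_{v\in Z}e(v)=m+\sum_{v\in Z}r'(v)$, the lemma follows.
\end{proof}

The next three lemmas exploit the fact that no tight set meets $Z$.

\begin{lemma}\label{lem:local}
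Let $G'$ arise from $G$ by adding at most $C$ edges, each with an end in $Z$, and deleting some edges and a vertex of $Z$. If $G'$ is $d$-colorable, then it is solvable.
\end{lemma}
\begin{proof}
A vertex set of $G'$ that contains a new edge meets $Z$ and does not contain $X$. Its potential in $G$ therefore exceeds $C$. So all potentials in $G'$ exceed $-1$, and minimality applies.
\end{proof}

\begin{lemma}\label{lem:near}
Let $y,y'$ be distinct vertices with $\phi(y)=\phi(y')$, and let $D$ be a set of $d-1$ other vertices that meets $Z$. If $D\cup\{y,y'\}$ contains at most $C$ nonadjacent pairs, then fewer than $\gamma d$ edges of $G[Z\cup D\cup\{y,y'\}]$ meet $D$.

Moreover, no clique $D$ of size $d-1$ that meets $Z$ has all its vertices joined by at least two edges to one vertex $y\notin D$.
\end{lemma}
\begin{proof}
For the second statement put $y'=y$. In both cases at least $\gamma d-C$ edges of $G[D\cup\{y,y'\}]$ meet $D$, and in the second case at least $\gamma d$ do. Let $T$ be the set of vertices of $D$ that lie in no nonadjacent pair of $D\cup\{y,y'\}$. Then $|T|\ge d-1-2C$.

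We claim that some set $S\supseteq\{y,y'\}$ satisfies
\[
\rho(S)+|S\cap T|\le\gamma-1.
\]
If $y=y'$ and $r(y)>0$, take $S=\{y\}$. Otherwise Lemma \ref{lem:identify} produces a smaller unsolvable $d$-colorable graph. That graph has a set of potential at most $-1$, and restoring $y$ and $y'$ to this set gives $S$.

As $\rho(S)>-1$, we have $|S\cap T|<\gamma$, and so $j=|D\setminus S|\ge2$. Adding $D\setminus S$ to $S$ adds at least $jd-\binom j2-C$ edges. Thus $R=S\cup D$ satisfies
\[
\rho(R)\le\gamma-1-\frac{j(d-j)}2+C.
\]
This is less than $-1$ if $2\le j\le d-2$. Hence $j=d-1$, and $\rho(R)\le\gamma d-1-E$, where $E$ is the number of edges of $G[R]$ meeting $D$.

It follows that $\rho(R)\le C$. Since $R$ meets $Z$, it is not tight, so $Z\subseteq X\subseteq R$. Finally, $\rho(R)>-1$ gives $E<\gamma d$, which proves both statements.
\end{proof}

If a cluster $T$ has no root slot, then the ends of its $d+1-|T|$ slots use at most $d-|T|$ colors. In this case we \emph{reserve} two slots whose ends have the same color, choosing two with the same end if possible. If $T$ has a root slot, then no slot is reserved.

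\begin{lemma}\label{lem:absorb}
Let $T\subseteq Z$ be a cluster, and let $v\in T$. Let $y\in Z$ be the end of exactly one slot, and suppose that this slot is not reserved. Suppose also that $a(y)<|T|$, that $e(y)\le a(y)+1$, and that absorbing $y$ adds at most $C$ edges. Then $y$ is low, and either $y$ is a twin of $v$ or $y$ has more twins than $v$.
\end{lemma}
\begin{proof}
Let $G'$ be obtained by absorbing $y$. It is unsolvable by Lemma \ref{lem:cluster}(1). The ends of the other slots use at most $d-|T|-1$ colors, so we can recolor $T\cup\{y\}$ to get a $d$-coloring of $G'$.

Consider a set $R\ni y$. If $X\not\subseteq R$, then $\rho(R)>C$, so $R$ has positive potential in $G'$. If $X\subseteq R\ne V$, then $G[R]$ has at least $d-1$ edges at $y$ and $G'[R]$ has at most $d$. By Lemma \ref{lem:positive}, the potential of $R$ stays above $-1$. The potential of $V$ does not decrease.

So $G'$ is a counterexample, and it has $a(y)$ fewer edges than $G$. Hence $a(y)=0$. Every pair of twins not containing $y$ remains a pair of twins in $G'$, and $y$ becomes a twin of $v$. The conclusion now follows from the maximality of the number of twin pairs.
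\end{proof}

\section{Large cliques}\label{sec:cliques}
A vertex $v\in Z$ is \emph{poor} if $a(v)+e(v)\le\lambda$. A \emph{large clique} is a maximal clique $K$ of $G$ with at least $d-t$ vertices, at least $d/2$ of which are poor. Apart from one edge to each other vertex of $K$, a poor vertex of $K$ has only $O(1)$ edges. We call these its \emph{outer edges}. It follows that $|K|=d+O(1)$, and that two large cliques with a common poor vertex differ in $O(1)$ vertices.

Fix a maximal family $\mathcal K$ of large cliques, no two of which share a poor vertex. For $K\in\mathcal K$, call a color \emph{frequent} if at least $d/100$ outer edges at poor vertices of $K$ lead to vertices of that color. There are $O(1)$ frequent colors. Let $K^\circ$ be the set of poor vertices of $K$ whose color is not frequent, so that $|K^\circ|\ge0.49d$. Put
\[
Z^\circ=\bigcup_{K\in\mathcal K}K^\circ,\qquad Z'=Z\setminus Z^\circ.
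\]

For $v\in V$, let the integer $\mu_K(v)$ be a median of the numbers $\|v,u\|$ with $u\in K^\circ$. Only $O(1)$ vertices outside $K$ have $\mu_K(v)\ge1$. If $v\in K^\circ$, then $\mu_K(v)=1$, and $\mu_{K'}(v)=0$ for all other $K'\in\mathcal K$. The \emph{deviation} of $v$ is
\[
\dev(v)=\sum_{K\in\mathcal K}\ \sum_{u\in K^\circ\setminus\{v\}}\big|\,\|v,u\|-\mu_K(v)\big|.
\]

Suppose that $u\in K^\circ$ contributes to $\dev(v)$. For at least half of the vertices $u'\in K^\circ$, the number $\mu_K(v)$ lies weakly between $\|v,u\|$ and $\|v,u'\|$. Choose such a partner $u'\ne v$ so that no outer edge at $u$ leads to the color $\phi(u')$, and no outer edge at $u'$ leads to the color $\phi(u)$. This rules out at most $d/100+O(1)$ choices.

Now add edges at $u$ and $u'$, at most as many as they have outer edges, until Lemma \ref{lem:swap} applies to them in one of the two orders. Then apply that lemma. We call the whole operation a \emph{swap at $v$}. It keeps the graph unsolvable and $\phi$ proper, and it lowers $\deg(v)$ by at least the contribution of $u$ to $\dev(v)$.

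Any bounded number of swaps can be performed in succession. To do so, we count added edges as outer edges and always choose a partner that is not incident with an edge added or removed by an earlier swap. We can also keep the partners outside any prescribed set of bounded size. The number of edges added by $n$ swaps is bounded by a function of $n$ alone.

\begin{lemma}\label{lem:dev}
If $v\in Z$ and $a(v)\le J$, then $\dev(v)\le a(v)$.
\end{lemma}
\begin{proof}
Otherwise, at most $J+1$ swaps at $v$ bring its degree below $d$, and we may then delete $v$. The result is unsolvable and $d$-colorable. Only $O_J(1)$ edges were added, each with an end in $Z^\circ$. This contradicts Lemma \ref{lem:local}.
\end{proof}

We next attach a cluster to each clique. Call $v\in Z$ \emph{needy} if $v$ is low and $e(v)\le1$. These are the only vertices with $b(v)<1$. If $K\in\mathcal K$ contains a needy vertex, choose one with the most twins, and let $T_K$ consist of this vertex and its twins in $Z$. Otherwise let $T_K=\emptyset$. All vertices of $T_K$ are needy, and $T_K\subseteq K$ because $K$ is maximal. In particular, the sets $T_K$ are disjoint.

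An \emph{anchor} of $K$ is a vertex $c\in Z$ that is the end of exactly one slot of $T_K$ and has $e(c)\ge a(c)+2$. A \emph{mate} of $K$ is a vertex of $K\cap Z$ that is the end of exactly one slot of $T_K$, where this slot is not reserved.

\begin{lemma}\label{lem:mates}
If $T_K\ne\emptyset$, then all but $O(1)$ vertices of $K\setminus T_K$ are mates. Every mate $y$ is an anchor or has $a(y)\ge|T_K|$.
\end{lemma}
\begin{proof}
A vertex of $T_K$ has $O(1)$ outer edges and at most one neighbor outside $Z$. This gives the first statement, and it shows that absorbing a mate adds $O(1)$ edges. By Lemma \ref{lem:absorb}, a mate violating the second statement would be needy and would have more twins than the vertices of $T_K$, contrary to their choice.
\end{proof}

If $K$ has an anchor, fix one and call it $c_K$. Match as many as possible of the other $d-|T_K|$ slots to distinct edges that join $c_K$ to $Z\setminus T_K$, each slot going to an edge with the same end. Since $\|c_K,Z\|\le d-2$, at least two of these slots remain \emph{unmatched}. We call $K$ \emph{special} if exactly two are unmatched, $|T_K|\ge0.6d$, and $a(c_K)<|T_K|$.

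\begin{lemma}\label{lem:special}
Let $y\in Z$.
\begin{enumerate}
\item If $y$ is the end of an unmatched slot of $T_K$, then $a(y)\ge|T_K|-a(c_K)-1$.
\item The sum of $|T_K|-a(c_K)-1$ over all unmatched slots of special cliques that end at $y$ is at most $a(y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If an unmatched slot ends at $y$, then more than $\|y,c_K\|$ slots end at $y$. So (1) follows from Lemma \ref{lem:cluster}(2) with $j=1$, unless $a(c_K)\ge|T_K|$, when it is trivial.

If $K$ is special, then every neighbor of $c_K$ in $Z\setminus T_K$ is the end of a slot. Thus every vertex of $Z$ in or adjacent to $T_K\cup\{c_K\}$ has at least $0.6d-1$ neighbors in $T_K$. The vertices of $T_K\cup\{c_K\}$ have at most $d$ edges to $Z$. Hence, for different special cliques, these sets are disjoint and not joined by any edge. Now (2) follows from Lemma \ref{lem:cluster}(2).
\end{proof}

\section{Discharging}\label{sec:dis}
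\subsection{A discharging lemma for vertices outside large cliques}
The next lemma shows that vertices lying in no clique of size close to $d$ force a large total excess. Kelly and Postle \cite{KP} proved an inequality of this kind for list coloring by probabilistic methods, and we borrow their device of making precolored vertices pay their neighbors. The lemma does not refer to our counterexample.

\begin{lemma}\label{lem:sparse}
Let $H$ be irreducible, and let $A$ be a set of vertices that lie in no clique of size at least $d-t$. Put $w(v)=\deg(v)-|N(v)|$ and
\[
\Phi(v)=a(v)+1+\min\{\eta w(v),10\lambda\}-\lambda\mathbf 1_A(v).
\]
Then $\sum_v\Phi(v)\ge\tau(|V(H)|)$, where $\tau(n)=\min\{n/2,\,d/4\}$.
\end{lemma}
\begin{proof}
Take a counterexample with the fewest vertices. It has at least two, since a lone vertex has $w(v)\ge d$. Write $\Phi(U)=\sum_{v\in U}\Phi(v)$, and let $\nu(U,U')$ be the number of adjacent pairs in $U\times U'$. For a nonempty proper subset $U$, applying the lemma to $H/\overline U$ gives
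\begin{equation}\label{eq:side}
\Phi(U)\ge\tau(|U|)-\eta\,\nu(U,\overline U).
\end{equation}
Taking $\overline U=\{y\}$ yields $\Phi(y)<\frac12+\eta|N(y)|$. As $|N(y)|=d+a(y)-w(y)$, every vertex $y$ therefore satisfies
\begin{equation}\label{eq:bounds}
a(y)\le2\eta d\qquad\text{and}\qquad w(y)\le d-9\lambda/\eta.
\end{equation}

Call $y$ \emph{plain} if $a(y)+\eta w(y)\le5\lambda$. Any other vertex has $\Phi(y)\ge4\lambda+1$, so it can give $3\lambda/d$ to each neighbor and keep at least $1$. After these transfers, some vertex $v$ still has less than $1$. This vertex lies in $A$, satisfies $a(v)+\eta w(v)<\lambda$, and has fewer than $d/3$ non-plain neighbors. In particular, $|N(v)|\ge d-\lambda/\eta$.

Call two nonadjacent neighbors $y,y'$ of $v$ a \emph{usable pair} if $w(y)+w(y')<d-4\lambda$. We claim that there are $\lambda$ disjoint usable pairs. If not, remove a maximal family of disjoint usable pairs from $N(v)$, leaving a set $N'$. By \eqref{eq:bounds}, a nonadjacent pair with a plain member is usable. So each $y\in N'$ is adjacent to all other plain vertices of $N'$, whence $|N(y)|\ge0.6d$ and $w(y)\le0.41d$. Any nonadjacent pair in $N'$ would then be usable. Thus $N'\cup\{v\}$ is a clique of size at least $d-\lambda/\eta-2\lambda\ge d-t$, contradicting $v\in A$.

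Let $B$ be the union of $\lambda$ disjoint usable pairs. For each pair in turn, apply Lemma \ref{lem:identify}(1) with $T=\{v\}$, then delete the identified vertex and turn its edges into root edges. At that moment the identified vertex has fewer than $d$ root edges, so the graph stays unsolvable by Lemma \ref{lem:cut}. Each step lowers $\deg(v)$ by one, so $v$ ends with degree less than $d$. Hence $(H/B)-v$ is unsolvable, and it has an irreducible induced subgraph, with vertex set $R$, say.

Put $U=\overline R$, $m=\nu(R,U\setminus B)$ and $n=\nu(R,B)$. Applying the lemma to this subgraph gives $\Phi(R)\ge\tau(|R|)+m-\eta n$. Together with \eqref{eq:side}, this yields
\[
\Phi(V(H))\ge\big(\tau(|R|)-2\eta n\big)+\big(\tau(|U|)+m/2\big).
\]
The first bracket is nonnegative because $n\le2\lambda\min\{|R|,2d\}$. The second is at least $d/4$, because $v\in U\setminus B$ implies $|U|+m\ge|N(v)|\ge d/2$. So $H$ is not a counterexample.
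\end{proof}

We return to $G$.

\begin{lemma}\label{lem:Zprime}
We have $|Z'|\le\frac1{50}\sum_{y\in Z'}b(y)+O(|\mathcal K|)$.
\end{lemma}
\begin{proof}
Assume that $Z'\ne\emptyset$, and put $H=G/\overline{Z'}$ and $\beta=\sum_{y\in Z'}(a(y)+e(y))$. Let $A$ be the set of vertices lying in no clique of $H$ of size at least $d-t$.

Such a clique has fewer than $d/2$ poor vertices. Otherwise it would differ from a member of $\mathcal K$ in $O(1)$ vertices, and so would meet $Z^\circ$. Thus each vertex of $Z'\setminus A$ has at least $d/3$ non-poor neighbors in $Z'$. A non-poor vertex $y$ has degree at most $2d(a(y)+e(y))/\lambda$. Hence $\lambda|Z'\setminus A|\le6\beta$.

In $H$ we have $w(y)=e(y)+\|y,Z^\circ\|+p(y)$. Only $O(|\mathcal K|)$ poor vertices $y\in Z'$ have $\mu_K(y)\ge1$ for some $K$. The other poor vertices of $Z'$ satisfy $\|y,Z^\circ\|\le a(y)$ by Lemma \ref{lem:dev}. Non-poor vertices satisfy $10\lambda\le10(a(y)+e(y))$. Using Lemma \ref{lem:parallel}, we get
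\[
\sum_{y\in Z'}\min\{\eta w(y),10\lambda\}\le11\beta+O(|\mathcal K|).
\]
Lemma \ref{lem:sparse} now gives $\lambda|A|\le|Z'|+12\beta+O(|\mathcal K|)$. Therefore $999|Z'|\le18\beta+O(|\mathcal K|)$, and the lemma follows since $0.99\beta\le\sum_{y\in Z'}b(y)$.
\end{proof}

\subsection{The discharging argument}
Give each $v\in Z$ the charge $b(v)-1$. By Lemma \ref{lem:Z}, the total is at most $402C$. Each vertex of $K^\circ$ passes its charge, and anything it receives, to the clique $K$. Each $y\in Z'$ acts as follows.
\begin{enumerate}
\item[(R1)] It sends $\dfrac{3b(y)}{4\|y,Z\|}$ along each of its edges to $Z^\circ$.
\item[(R2)] If $a(y)\le J$, it sends a further $\frac15$ along each edge to a set $K^\circ$ with $\mu_K(y)=0$.
\item[(R3)] If $a(y)>J$, then for each unmatched slot of a special clique $K$ that ends at $y$, it sends $\frac15(|T_K|-a(c_K)-1)$ to $K$.
\end{enumerate}
By Lemmas \ref{lem:dev} and \ref{lem:special}, rules (R2) and (R3) cost $y$ at most $a(y)/5$. So $y$ keeps at least $b(y)/20-1$.

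We record two consequences of (R1). First, $y$ sends at least $\frac38\min\{1,a(y)/d\}$ along each edge to $Z^\circ$. Second, each non-poor vertex of $K\cap Z$ sends at least $1$ to $K$ in total.

\begin{claim}\label{cl:big}
If $|T_K|\ge2$, then $K$ ends with charge at least $d/20$.
\end{claim}
\begin{proof}
Write $T=T_K$, $s=|T|$ and $\xi=s/d$. Since $G$ has no $K_{d+1}$, we have $\xi\le1$. Define the \emph{yield} of a slot ending at $y\in Z$ to be $\min\{2,\,3b(y)/(4\|y,Z\|)\}$. Any other slot is \emph{exterior}, and its yield is $0.99$.

Regard each vertex of $T$ as having charge $-1$. A slot of yield $\theta$ then brings $K$ at least $\theta s-O(1)$. For an exterior slot this comes from the term $0.99e(v)$ in $b(v)$, and for a slot ending in $Z'$ it comes from (R1). A slot ending in $Z^\circ$ has $\theta=O(1/d)$.

By Lemma \ref{lem:mates}, every mate $y$ has $b(y)\ge1.98$. So all but $O(1)$ vertices of $K\setminus T$ contribute at least $0.98$ each to $K$. Consequently, if some set of at most four slots has total yield $\Theta$, then $K$ ends with at least
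\[
\big(0.98-1.98\xi+\xi\Theta\big)d-O(1).
\]
The bracket is at least $0.08$ if $\Theta\ge1.1\xi$, and at least $0.06$ if $\Theta\ge0.75\xi$ and $\xi\le0.6$. It suffices to establish one of these alternatives. We suppress errors of size $O_J(1/d)$ in the yields.

\medskip\noindent\textbf{Case 1:} $K$ has an anchor.
Put $\alpha=\min\{a(c_K)/d,\xi\}$. As $b(c_K)\ge1.99a(c_K)$ and $\|c_K,Z\|\le d$, the slot at $c_K$ yields at least $1.4\alpha$. By Lemma \ref{lem:special}(1), each unmatched slot yields at least $\frac38(\xi-\alpha)$. So we always have $\Theta\ge0.75\xi$. We have $\Theta\ge1.1\xi$ if at least three slots are unmatched or if $\alpha=\xi$.

We may therefore assume that $K$ is special. Counting (R3), each unmatched slot now yields at least $(\frac38+\frac15)(\xi-\alpha)$. This bound also holds when (R3) does not apply, since then the slot is exterior, or its end has excess at most $J$ and $\xi-\alpha=O_J(1/d)$. Hence $\Theta\ge1.15\xi$.

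\medskip\noindent\textbf{Case 2:} $K$ has no anchor.
Each mate has excess at least $s$, so three mates would give $\Theta\ge\frac98\xi$. We may thus assume that $T$ has $O(1)$ slots and that $s=d-O(1)$.

We claim that each unreserved slot yields at least $\frac38$. This is clear if it is exterior. If its end is shared with another slot, then that end has excess at least $2s-d$. Otherwise its end $y$ is not a twin of the vertices of $T$, and all twins of $y$ are ends of slots. So $y$ has $O(1)$ twins, and Lemma \ref{lem:absorb} gives $a(y)\ge s$.

The two reserved slots, if present, together yield at least $\frac38$. Indeed, if neither is exterior or shares its end with another slot, then their ends $y,y'$ are nonadjacent, and Lemma \ref{lem:cluster}(2) gives $a(y)+a(y')\ge s-1$.

So we are done if there are at least four slots. We are also done if there are three slots and one is exterior, or two slots and one is a root slot. If there is only one slot, then $G$ contains $K_{d+1}$ or $\rho(T)=-1$, and both are impossible. If there are two slots and neither is a root slot, then $D=T$ contradicts Lemma \ref{lem:near}.

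It remains to consider three slots, all ending in $Z$. If the reserved slots have the same end, then all three slots yield at least $\frac38$. Otherwise the three ends are distinct. Let $c$ be the end of the unreserved slot, so that $a(c)\ge s$. If $e(c)\ge d/2$, then this slot yields at least $0.74$, and $\Theta\ge1.11$. If $e(c)<d/2$, then $\|c,Z\|\ge s+d/2$. In that case at least $\binom s2+3s+d/2>\gamma d$ edges of $G[Z]$ meet $D=T\cup\{c\}$, which contradicts Lemma \ref{lem:near}.
\end{proof}

Call $u\in Z^\circ$ \emph{regular} if $a(u)=1$ and $e(u)=0$. A vertex of $Z^\circ$ that is neither regular nor needy has charge at least $0.98$.

\begin{claim}\label{cl:small}
If $|T_K|\le1$, then $K$ has $O(1)$ needy vertices and ends with charge at least $J/20-O(1)$.
\end{claim}
\begin{proof}
The first assertion follows from Lemma \ref{lem:mates}. Suppose that the positive contributions to $K$ add up to less than $J/20$. Then all but $O_J(1)$ vertices of $K^\circ$ are regular. Hence the set $D_K=\{y:\mu_K(y)\ge1\}$, which contains $K$, is a subset of $Z$. Each non-poor vertex of $K$ sends at least $1$ to $K$, so $|K^\circ|=d-O_J(1)$ and $|D_K\setminus K^\circ|=O_J(1)$.

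Every $y\in D_K$ has $a(y)\le J$, since otherwise it sends at least $\frac{3J}{8d}\cdot0.24d>J/20$ to $K$. By Lemma \ref{lem:dev}, its deviation is at most $J$, and its degree then forces $\mu_K(y)=1$. Thus $D_K$ contains $O_J(1)$ nonadjacent pairs.

Suppose that $|D_K|\ge d+1$. Choose $d+1$ of its vertices. Two of them have the same color, and we let $D$ be the set of the others. All but $O_J(1)$ vertices of $D$ have $d+1$ edges to $Z$. So at least $\gamma d+d/2-O_J(1)$ edges of $G[Z]$ meet $D$, contradicting Lemma \ref{lem:near}.

Therefore $|D_K|\le d$. All but $O_J(1)$ regular vertices $u\in K^\circ$ have exactly one edge to each vertex of $D_K\setminus K^\circ$. Apart from one edge to each other vertex of $D_K$, such a vertex $u$ has at least two edges. At most one of these ends in $Z^\circ$, since $\dev(u)\le1$. So one of them ends at a vertex $y\in Z'$ with $\mu_K(y)=0$. By (R1) or (R2), this edge carries at least $3J/(8d)$. These contributions total more than $J/20$, a contradiction.
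\end{proof}

Let $\mathrm{ch}(K)$ be the final charge of $K$. Summing all charges and using Lemma \ref{lem:Zprime}, we obtain
\[
402C\ge\frac3{100}\sum_{y\in Z'}b(y)+\sum_{K\in\mathcal K}\big(\mathrm{ch}(K)-O(1)\big).
\]
As $J$ is large, each term of the last sum is at least $1$. From now on, \emph{bounded} means $O_C(1)$. We see that $|\mathcal K|$, $\sum_{y\in Z'}b(y)$ and every $\mathrm{ch}(K)$ are bounded, and so is $|Z'|$ by Lemma \ref{lem:Zprime}.

By Claim \ref{cl:big}, every $K$ has $|T_K|\le1$. Claim \ref{cl:small} then shows that all but boundedly many vertices of $Z^\circ$ are regular. In particular, $K\subseteq Z$ and $|K^\circ|=d-O_C(1)$ for every $K\in\mathcal K$.

To finish, we reduce the unsolvable graph $G/\overline Z$ to the empty graph by steps that preserve unsolvability. The medians $\mu_K$ are kept fixed throughout.

\medskip\noindent\textbf{Step 1.}
While some vertex of $Z'$ has deviation greater than its current excess, use swaps to bring its degree below $d$, and delete it. This takes boundedly many swaps. Each remaining $y\in Z'$ has bounded excess and bounded deviation, so $\sum_K\mu_K(y)\le1$. Let $D_K$ now denote the set of remaining vertices with $\mu_K=1$. These sets are disjoint.

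\medskip\noindent\textbf{Step 2.}
Call $u\in K^\circ$ \emph{typical} if it is regular, no swap has changed its edges, and $\|u,y\|=\mu_K(y)$ for every remaining $y\in Z'$. All but boundedly many vertices of $K^\circ$ are typical. A typical vertex has degree at most $d+1$ and is adjacent to the rest of $D_K$, so $|D_K|\le d+2$. Its other edges all end in $Z^\circ$ and contribute to its deviation.

For each $K$, successively \emph{mark} four typical vertices and remove these other edges by swaps, never using a marked vertex as a partner. Each marked vertex of $K$ then has degree $|D_K|-1$.

\medskip\noindent\textbf{Step 3.}
While $|D_K|>d$, two vertices of $D_K$ have the same color. Identify them by Lemma \ref{lem:identify}(1), taking $T$ to be the set of all other typical and marked vertices of $K^\circ$. The identified vertex counts as neither typical nor marked. This happens at most twice for each $K$. Afterwards each $K$ still has two marked vertices, and they have degree less than $d$.

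\medskip\noindent\textbf{Step 4.}
Delete the marked vertices. Every typical vertex now has degree less than $d$, so delete these as well. Boundedly many vertices remain. They have boundedly many root edges, and the multiplicities between them are bounded; for pairs inside $Z'$, this follows from Lemma \ref{lem:parallel} applied to $G/\overline{Z'}$. So all remaining degrees are less than $d$, and we may delete every vertex.

\medskip
The empty graph is solvable, so we have reached a contradiction. This proves Theorem \ref{thm:main}.\qed

\section{Density of critical graphs}\label{sec:crit}
We use two known facts.
\begin{itemize}
\item If the graph polynomial of $F$ has a monomial with nonzero coefficient in which each $x_v$ has exponent less than $\ell(v)$, then $F$ is colorable from lists of sizes $\ell(v)$ \cite{AT}, also online \cite{Schauz10}.
\item If $G[S]$ is online colorable from lists of size $d$, and $G-S$ is online colorable from lists of sizes $d-\|v,S\|$, then $\chi_P(G)\le d$ \cite{Schauz09}.
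\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:crit}]
Let $d=k-1$, and let $G$ be $k$-critical for a parameter $\psi\in\{\chi,\chi_\ell,\chi_P,\AT\}$. The hypothesis on the number of edges says that $\rho(V(G))>-1$.

Suppose that some set has potential at most $-1$, and let $S$ be a maximal such set. Then $S$ is a nonempty proper subset of $V(G)$. So $\psi(G[S])\le d$, and $G-S$ is $d$-colorable. By the maximality of $S$, all potentials in $G/S$ are nonnegative, and so $G/S$ is solvable by Theorem \ref{thm:main}. By Lemma \ref{lem:cut} when $\psi=\AT$, and by the facts above otherwise, we get $\psi(G)\le d$. This is a contradiction.

Thus every set has potential greater than $-1$. By Theorem \ref{thm:main}, each subgraph $F\subseteq G$ with $\chi(F)\le d$ has $\AT(F)\le d$. So on every subgraph of $G$, either all four parameters are at most $d$ or none is. Hence $G$ is $k$-critical for all four.
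\end{proof}

Finally, we show that the threshold in Theorem \ref{thm:intro} is sharp.

\begin{proposition}\label{prop:sharp}
For every $d\ge3$ and $\varepsilon>0$, there is a $d$-colorable graph $G$ with $\chi_\ell(G)>d$ and $\mad(G)<d+1-\frac2d+\varepsilon$.
\end{proposition}
\begin{proof}
Let $G_0$ be a bipartite graph with $\chi_\ell(G_0)>d$, such as $K_{d,d^d}$. Form $G_{i+1}$ from $G_i$ by replacing each edge $uv$ with a new copy of $K_d$, in which one vertex is joined to $u$ and the others are joined to $v$.

A $d$-coloring of $G_i$ extends to $G_{i+1}$, by giving the new neighbor of $u$ the color of $v$. A list assignment that admits no coloring also extends: if the new clique receives the list of $u$, then $u$ and $v$ still cannot have the same color. So each $G_i$ is $d$-colorable and has $\chi_\ell(G_i)>d$.

Let $S\subseteq V(G_{i+1})$. If $S$ contains $j<d$ vertices of the clique replacing $uv$, then these vertices and their edges contribute at least $\gamma j-\binom j2-j\ge0$ to $\rho(S)$. If $j=d$, they contribute $-1$ when $u,v\in S$, and at least $0$ otherwise. Hence the potential of $S\cap V(G_i)$ in $G_i$ is at most $\rho(S)$. If $\rho(S)<0$, then $S\cap V(G_i)\ne S$, because $V(G_i)$ is independent in $G_{i+1}$.

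By induction, a set of negative potential in $G_i$ has at least $i$ vertices and potential at least $-|E(G_0)|$. Therefore $\mad(G_i)\le2\gamma+2|E(G_0)|/i$, and we may take $G=G_i$ for large $i$.
\end{proof}

\end{document}
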